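\documentclass[1p]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newdefinition{definition}[theorem]{Definition}

\begin{document}

\begin{frontmatter}
\title{THE $Q$-MATRIX PROBLEM FOR MARKOV CHAINS WITH STABLE AND INSTANTANEOUS STATES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which matrices are the derivative at zero of a Markov transition function on a countable set. Feller answered this question when all states are stable, and Williams when all are instantaneous. For the mixed case we give two explicit necessary conditions. We show that they are sufficient whenever a fast-forwarded version of Williams' safety condition holds, with no restriction on the stable states. The transition function is obtained as a limit of finite state chains embedded in $\ell_1$. We then show that without the safety condition no criterion of this kind exists: the set of realisable matrices is complete analytic, and hence not Borel.
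\end{abstract}
\end{frontmatter}

\section{Introduction}

A Markov transition function $P$ on a countable set always has a derivative $Q=P'(0)$, but a diagonal entry of $Q$ may equal $-\infty$ \cite{Kolmogorov}. Such a state is called instantaneous, and the other states are called stable. The $Q$-matrix problem asks which matrices arise in this way. Here we treat matrices with states of both kinds. We solve the problem for all matrices that satisfy a safety condition, and we prove that for general matrices it has no solution by a Borel criterion.

Our existence proof follows the scheme by which Baeumer, Kov\'acs and Sankaranarayanan \cite{BKS} identified boundary conditions for fractional diffusion. One writes down finite rate matrices in which a particle leaving the state space is put back at a prescribed point, and the time spent outside is deleted (fast-forwarding). One then regards these chains as operators on a single space and passes to the limit as in the Trotter--Kato Theorem. For us the boundary consists of all ways of leaving the stable states. Since $P'(0)$ is not continuous under this convergence, we select the limit by Baire's theorem. This also gives a short proof of Williams' theorem.

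Totally stable matrices were settled by Feller \cite{Feller} and totally instantaneous ones by Williams \cite{Williams67,Williams}. Our necessity argument develops the latter's ideas. In the mixed case, Kolmogorov's example was analysed in \cite{KR,Reuter}, and Chen and Renshaw \cite{CR} gave criteria for conservative matrices with one instantaneous state. Further families are treated in \cite{Hou}, and special cases of Corollary \ref{cor} may be found in that literature. To our knowledge the general mixed case has remained open. Approximation by time-changed finite chains goes back to \cite{Freedman,RW}. The use of descriptive set theory to rule out a criterion is modelled on results such as \cite{FRW}, and the coding of trees by infinite matching problems is a known device, cf.\ \cite{AMS}.

\subsection{Preliminaries and notation for Markov chains}

Let $E$ be countable. Matrices act on row vectors in $\ell_1(E)$, with norm $\|\cdot\|$, and on bounded column vectors. We write $\delta_i$ for a unit row vector and $\one$ for the constant column. A \emph{transition function} is a strongly continuous semigroup $P(t)=(p_{ij}(t))$ of positive contractions on $\ell_1(E)$. It is \emph{honest} if $P(t)\one=\one$. Its resolvent is $R(\lambda)=\int_0^\infty e^{-\lambda t}P(t)\,dt$.

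We use the following classical facts \cite{Chung,Anderson}. The derivatives $q_{ij}=p_{ij}'(0)$ exist and satisfy
\begin{equation}\label{rate}
0\le q_{ij}<\infty\quad(i\ne j),\qquad \sum_{j\ne i}q_{ij}\le q_i:=-q_{ii}\le\infty .
\end{equation}
They are recovered from the resolvent by
\begin{equation}\label{abel}
q_{ij}=\lim_{\lambda\to\infty}\lambda\big(\lambda R_{ij}(\lambda)-\delta_{ij}\big).
\end{equation}
The first entrance decomposition gives
\begin{equation}\label{entrance}
R_{kc}(\lambda)\le R_{cc}(\lambda),\qquad R_{kl}(\lambda)R_{cc}(\lambda)\ge R_{kc}(\lambda)R_{cl}(\lambda).
\end{equation}
Finally, if $g$ is bounded and $f=R(\lambda)g$, then
\begin{equation}\label{gen}
\lim_{t\downarrow0}t^{-1}\big(P(t)f(i)-f(i)\big)=\lambda f(i)-g(i).
\end{equation}

A matrix satisfying \eqref{rate} is a \emph{rate matrix}. It is \emph{realisable} if it equals $P'(0)$ for some transition function. Row $i$ is \emph{conservative} if $\sum_{j\neq i}q_{ij}=q_i$, finite or not. From now on, sums of the form $\sum_x q_{ix}(\cdots)$ omit $x=i$.

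Let $\cR$ be the set of \emph{pseudo-resolvents}, that is, families of non-negative matrices $R(\lambda)$, $\lambda>0$, with
$$\lambda R(\lambda)\one\le\one,\qquad R(\lambda)-R(\mu)=(\mu-\lambda)R(\lambda)R(\mu).$$
We call $R$ honest if $\lambda R(\lambda)\one=\one$. We say that $R^n\to R$ if every row of $R^n(1)$ converges in $\ell_1(E)$ to the corresponding row of $R(1)$.

\begin{lemma}\label{TK}
The space $\cR$ is Polish, the honest elements form a closed subset, and each map $R\mapsto R_{ij}(\lambda)$ is continuous. If $\limsup_{\lambda\to\infty}\lambda R_{ii}(\lambda)=1$ for all $i$, then $R$ is the resolvent of a transition function, which is honest if $R$ is.
\end{lemma}

\begin{proof}
This is the resolvent part of the Trotter--Kato Theorem \cite[Section III.4]{EN}. For $|\lambda-\mu|<\mu$ we have $R(\lambda)=\sum_{k\ge0}(\mu-\lambda)^kR(\mu)^{k+1}$. So strong convergence at $\lambda=1$ spreads to all $\lambda>0$, and the limit lies in $\cR$. Thus $\cR$ is identified with a closed subset of $\ell_1(E)^E$, and the first claims follow. Since $\|\lambda\delta_iR(\lambda)-\delta_i\|\le2(1-\lambda R_{ii}(\lambda))$, the last hypothesis makes the common range of the $R(\lambda)$ dense. The Hille--Yosida Theorem then applies.
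\end{proof}

\subsection{The minimal chain and its exit measures}

Fix a rate matrix $Q$. Let $I=\{a:q_a=\infty\}$ and $J=E\setminus I$, and assume $I\neq\emptyset$. For each $j\in J$ add a point $j^\dagger$ and put $q_{jj^\dagger}=q_j-\sum_{k\in E}q_{jk}$. All other rates into $J^\dagger=\{j^\dagger:j\in J\}$ are zero.

The \emph{minimal chain} waits in $j\in J$ for an exponential time of rate $q_j$ and then jumps to $x\in E\cup J^\dagger$ with probability $q_{jx}/q_j$. The points of $I\cup J^\dagger$, and the states with $q_j=0$, are absorbing. Let $\PP_j$ be its law started at $j$, let $Y=(Y_n)_{n\geq0}$ be its jump chain, and let $\zeta$ be the total time it spends in $J$. Let $\Phi(\lambda)$ be Feller's minimal resolvent on $J$, extended by zero to $E\times E$. It satisfies the backward and forward equations, and its derivative is $(q_{jk})_{j,k\in J}$. Moreover
$$\lambda\Phi(\lambda)\one(j)=\EE_j[1-e^{-\lambda\zeta}],$$
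and $\Phi(\lambda)\one$ is the least $v\ge0$ with $(\lambda+q_j)v(j)\ge1+\sum_{k\in J}q_{jk}v(k)$ on $J$ \cite{Anderson}.

Let $\Omega$ be the path space of $Y$ and $\cT$ the $\sigma$-field of shift-invariant events. For an absorbing point $x$, let $[x]$ be the set of paths that are eventually equal to $x$. A set $B\in\cT$ either contains $[x]$ or is disjoint from it. In the first case we write $x\in B$. The \emph{exit measure} of $a\in I$ is the measure
$$\mu_a=\sum_{j\in E}q_{aj}\PP_j\quad\text{on }\cT .$$
Fix a probability $\pi=\sum_{j\in E}\pi_j\PP_j$ on $\cT$ with all $\pi_j>0$. Then $\mu_a$ has the density $\varphi_a=\sum_jq_{aj}\,d\PP_j/d\pi$, with values in $[0,\infty]$. Put
$$Z_a=[a]\cup\{\varphi_a=\infty\},\qquad Z=\bigcup_{a\in I}Z_a,\qquad \hat q_{ac}=\mu_a(Z_c)\quad(a\ne c).$$
The set $Z_c$ consists of the exits that must be identified with $c$. So $\hat q$ is the matrix of rates on $I$ after fast-forwarding through $J$. It does not depend on $\pi$.

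\section{The main results}

\subsection{Conditions for existence}

We consider three conditions.
\begin{itemize}
\item[(T)] For every $a\in I$,\quad $\displaystyle\sum_{j\in J}q_{aj}\,\EE_j[1-e^{-\zeta}]<\infty$.
\item[(N)] For all distinct $a,b\in I$ we have $\hat q_{ab}<\infty$ and
$$\sum_{c\in I\setminus\{a,b\}}\hat q_{ac}\wedge\hat q_{bc}+\int_{\Omega\setminus Z}\varphi_a\wedge\varphi_b\,d\pi<\infty .$$
\item[(S)] There is an infinite set $K\subset I$ with $\sum_{c\in K\setminus\{a\}}\hat q_{ac}<\infty$ for every $a\in I$.
\end{itemize}
Condition (T) limits the time that excursions from $a$ spend in stable states. Condition (N) says that two instantaneous states do not compete for the same exits. The safety condition (S) provides spare states that the construction may move around. If $J=\emptyset$, then (T) is void, $\hat q=q$, the integral vanishes, and (N) and (S) are the conditions of Williams \cite{Williams}.

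Suppose all $\hat q_{ac}$ are finite. A diagonal argument shows that (S) fails exactly when there are a finite set $F\subset I$ and $\varepsilon>0$ with
\begin{equation}\label{notS}
\sum_{a\in F}\hat q_{ac}\ge\varepsilon\qquad\text{for all }c\in I\setminus F.
\end{equation}

\begin{theorem}\label{main}
Every realisable matrix with $I\ne\emptyset$ satisfies {\rm(T)} and {\rm(N)}. Conversely, a rate matrix satisfying {\rm(T)}, {\rm(N)} and {\rm(S)} is realised by an honest transition function.
\end{theorem}

The stable part of $Q$ is arbitrary here. It may be infinite, unbounded, explosive and non-conservative.

\begin{corollary}\label{cor}
Let $Q$ be a rate matrix with $I\neq\emptyset$.
\begin{enumerate}
\item[(a)] If the rates $q_j$, $j\in J$, are bounded, then $Q$ is realisable if and only if {\rm(T)}, {\rm(N)} and {\rm(S)} hold.
\item[(b)] If $I$ is finite and all rows are conservative, then $Q$ is realisable if and only if {\rm(T)} and {\rm(N)} hold.
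\end{enumerate}
In both cases the realisation can be taken to be honest.
\end{corollary}

\subsection{Matrices without the safety condition}

Give the space $[-\infty,\infty]^{E\times E}$ of matrices the product topology. A condition built from the entries of $Q$ by countably many arithmetic operations, limits, suprema and quantifiers over countable sets defines a Borel set. This includes conditions expressed in this way through $\Phi$. By \eqref{notS} it also includes Williams' conditions. No such condition can answer the general $Q$-matrix problem.

\begin{theorem}\label{nonborel}
Let $E$ be infinite. The realisable matrices form a complete analytic set, and so do the matrices realised by an honest transition function. In particular, neither set is Borel. They are already non-Borel within a compact family of matrices that satisfy {\rm(T)} and {\rm(N)} and whose stable rows are conservative.
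\end{theorem}

Table \ref{results} summarises the situation. Theorem \ref{nonborel} does not exclude explicit criteria for smaller classes in which (S) fails. Corollary \ref{cor} gives two such criteria, and we do not treat others.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
Class of rate matrices & Realisable exactly when & Reference\\ \hline
$I=\emptyset$ & always & \cite{Feller}\\
$J=\emptyset$ & (N), (S) & \cite{Williams}\\
(S) holds & (T), (N) & Theorem \ref{main}\\
$I\ne\emptyset$, bounded stable rates & (T), (N), (S) & Corollary \ref{cor}\\
$I$ finite, conservative rows & (T), (N) & Corollary \ref{cor}\\
all & no Borel criterion exists & Theorem \ref{nonborel}\\ \hline
\end{tabular}
\caption{\label{results}Answers to the $Q$-matrix problem.}
\end{table}

\section{Admissible sets and the necessary conditions}\label{secnec}

\subsection{Admissible sets}

\begin{definition}
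A set $B\in\cT$ is \emph{admissible} if $\mu_c(\Omega\setminus B)<\infty$ for all $c\in I$ with $c\in B$, and $\mu_c(B)<\infty$ for all other $c\in I$.
\end{definition}

The admissible sets form an algebra. Up to a $\pi$-null set, an admissible $B$ contains $Z_c$ if $c\in B$, and is disjoint from $Z_c$ otherwise. Under (T) each $[j^\dagger]$ is admissible, because for $k\in J$
$$\EE_k[1-e^{-\zeta}]\ge\frac{\PP_k(Y\text{ visits }j)}{1+q_j}\ge\frac{\PP_k([j^\dagger])}{1+q_j}.$$

\begin{proposition}\label{adm}
Condition {\rm(N)} holds if and only if the admissible sets separate the points of $I$. In that case the $Z_c$ are disjoint up to null sets. Moreover, for each $c\in I$ there is a decreasing sequence of admissible sets containing $c$ whose intersection is $Z_c$ up to a null set.
\end{proposition}

The proof is given in Section \ref{secadm}.

\subsection{Necessity of (T) and (N)}

Let $P$ realise $Q$. Adjoin an absorbing state so that $P$ becomes honest on a set $\hat E\supset E$. Put $r(k)=\delta_kR(1)$ and $R_{cc}=R_{cc}(1)$. The vectors $r(k)$ are distinct, since $R(1)$ is injective.

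Let $\cC$ be the set of non-negative $\nu\in\ell_1(\hat E)$ with $\|\nu\|\le1$ such that, for all $c\in I$,
$$v_c(\nu):=1-\nu(c)/R_{cc}\ge0\qquad\text{and}\qquad\nu\ge(1-v_c(\nu))\,r(c).$$
This set is convex and compact for pointwise convergence. By \eqref{entrance} it contains every $r(k)$. The non-negative vector $\nu-(1-v_c(\nu))r(c)$ has norm at most $v_c(\nu)$, so
\begin{equation}\label{dist}
\|\nu-r(c)\|\le2v_c(\nu),\qquad\nu\in\cC .
\end{equation}
We abbreviate $v_c(r(x))$ to $v_c(x)$.

\begin{lemma}\label{vlemma}
One can define $r(j^\dagger)\in\cC$ so that, for $j\in J$ and $c\in I$,
\begin{gather}
(1+q_j)r(j)=\delta_j+\sum_xq_{jx}r(x),\qquad(1+q_j)v_c(j)=1+\sum_xq_{jx}v_c(x),\label{back}\\
\sum_{k\in E}q_{ck}v_c(k)\le\lim_{t\downarrow0}\frac1t\sum_{k\in\hat E}p_{ck}(t)v_c(k)<\infty .\label{flux}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{gen}, $t^{-1}\sum_{k\ne j}p_{jk}(t)r(k)$ converges pointwise to $(1+q_j)r(j)-\delta_j$. Let $G\subset E\setminus\{j\}$ be finite. The terms with $k\notin G$ have total weight tending to $q_j-\sum_{k\in G}q_{jk}$. Hence
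$$(1+q_j)r(j)-\delta_j-\sum_{k\in G}q_{jk}r(k)\in\Big(q_j-\sum_{k\in G}q_{jk}\Big)\cC .$$
Letting $G$ increase to $E\setminus\{j\}$ gives the first identity in \eqref{back}. The second is its $c$-coordinate. For \eqref{flux}, apply \eqref{gen} at $i=c$ to $f=R(1)1_{\{c\}}=R_{cc}(1-v_c)$ and use Fatou's lemma.
\end{proof}

\begin{proposition}\label{nec}
Conditions {\rm(T)} and {\rm(N)} hold. Moreover, if $a\in I$ and $\theta>0$ differs from all the numbers $\|r(c)-r(a)\|$, $c\in I$, then
$$B(a,\theta)=\big\{\limsup_n\|r(Y_n)-r(a)\|<\theta\big\}$$
is admissible.
\end{proposition}

\begin{proof}
By \eqref{back} and minimality, $v_c\ge\Phi(1)\one$ on $J$. So \eqref{flux} gives (T).

Since $v_c\le1$, \eqref{back} also gives $q_jv_c(j)\ge\sum_xq_{jx}v_c(x)$. Thus $v_c(Y_n)$ is a non-negative supermartingale. Let $\delta=\big|\theta-\|r(c)-r(a)\|\big|>0$. By \eqref{dist}, a path with $\sup_nv_c(Y_n)<\delta/4$ lies in $B(a,\theta)$ if and only if $c$ does. By the maximal inequality, the remaining paths have $\mu_c$-measure at most $4\delta^{-1}\sum_kq_{ck}v_c(k)<\infty$. So $B(a,\theta)$ is admissible. As $r$ is injective, these sets separate the points of $I$, and Proposition \ref{adm} gives (N).
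\end{proof}

\section{Extension of a finite state chain to a pseudo-resolvent}

We now describe how a finite matrix is turned into an element of $\cR$. The formula is the classical resolvent decomposition, cf.\ \cite{Rogers,CR}. We include the proof because we allow the chain to spend no time in some states.

Let $\Psi$ be the resolvent of a transition function on $E'\subset E$, extended by zero to $E\times E$, and let $(q'_{ij})_{i,j\in E'}$ be its derivative. Let $F\subset E\setminus E'$ be finite. For $\lambda>0$ let $H(\lambda)$, $\Lambda(\lambda)$ and $M(\lambda)$ be matrices indexed by $E\times F$, $F\times E$ and $F\times F$. We assume the following.
\begin{itemize}
\item $H$ and $\Lambda$ are non-negative, and $H_{ab}=\Lambda_{ab}=\delta_{ab}$ for $a,b\in F$.
\item The rows of $\Lambda$ are summable and supported in $E'\cup F$.
\item The off-diagonal entries of $M$ are non-positive.
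\item For all $\lambda,\mu>0$,
\end{itemize}
\begin{gather}
\begin{aligned}
H(\lambda)-H(\mu)&=(\mu-\lambda)\Psi(\lambda)H(\mu),\\
\Lambda(\lambda)-\Lambda(\mu)&=(\mu-\lambda)\Lambda(\lambda)\Psi(\mu),\\
M(\lambda)-M(\mu)&=(\lambda-\mu)\Lambda(\lambda)H(\mu),
\end{aligned}\label{ids}\\
\lambda\Psi(\lambda)\one+H(\lambda)\one\le\one,\qquad M(\lambda)\one\ge\lambda\Lambda(\lambda)\one .\label{mass}
\end{gather}

\begin{lemma}\label{glue}
The family $R=\Psi+HM^{-1}\Lambda$ belongs to $\cR$. It is honest if equality holds in \eqref{mass}. Suppose also that the limits
$$q'_{ib}=\lim_{\lambda\to\infty}\lambda H_{ib}(\lambda),\qquad q'_{aj}=\lim_{\lambda\to\infty}\lambda\Lambda_{aj}(\lambda)\qquad(i,j\in E',\ a,b\in F)$$
exist and are finite. Then $q'_{ab}=\lim_{\lambda\to\infty}(\lambda\delta_{ab}-M_{ab}(\lambda))$ exists for $a,b\in F$, and for all $i,j\in E'\cup F$,
$$\lambda R_{ii}(\lambda)\to1,\qquad\lambda(\lambda R_{ij}(\lambda)-\delta_{ij})\to q'_{ij}.$$
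\end{lemma}

\begin{proof}
The row sums of $M$ are positive, so $N=M^{-1}$ exists and is non-negative. By \eqref{mass}, $\lambda R\one\le\lambda\Psi\one+H\one\le\one$. Writing the arguments as subscripts, \eqref{ids} gives
\begin{align*}
(\mu-\lambda)R_\lambda R_\mu={}&\Psi_\lambda-\Psi_\mu+(H_\lambda-H_\mu)N_\mu\Lambda_\mu+H_\lambda N_\lambda(\Lambda_\lambda-\Lambda_\mu)\\
&+H_\lambda N_\lambda(M_\mu-M_\lambda)N_\mu\Lambda_\mu=R_\lambda-R_\mu .
\end{align*}

Since $\Lambda H\ge\Id$, the entries of $M(\lambda)-\lambda\Id$ are non-decreasing. So the limits $q'_{ab}$ exist, and they are finite off the diagonal. Next, $M(\lambda)-M(1)=(\lambda-1)\Lambda(1)H(\lambda)$, and $H_{ib}(\lambda)\to0$ for $i\in E'$. Dominated convergence gives $M(\lambda)/\lambda\to\Id$.

Write $M=D-W$, where $D$ is the diagonal part. Then $W$ is bounded as $\lambda\to\infty$, so $N=D^{-1}+D^{-1}WD^{-1}+O(\lambda^{-3})$. This proves the claim on $F\times F$, where $R=N$. On $E'\times F$ we have $R=HN$, and on $F\times E'$ we have $R=N\Lambda$; there the claim follows from $\lambda N\to\Id$. On $E'\times E'$ we have $R_{ij}=\Psi_{ij}+O(\lambda^{-3})$.
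\end{proof}

We also record a consequence of the second identity in \eqref{ids}. For any row $\Lambda$ satisfying it,
\begin{equation}\label{onepoint}
\lambda\Lambda(\lambda)\one-\mu\Lambda(\mu)\one=(\lambda-\mu)\,\Lambda(\lambda)\big(\one-\mu\Psi(\mu)\one\big).
\end{equation}

\section{Finite state approximations and the associated matrices}

In this section $Q$ satisfies (T) and (N).

\begin{definition}
A \emph{model} $(F,\rho,w)$ consists of a non-empty finite set $F\subset I$, a map $\rho:\Omega\to F$, and extra rates $0\le w_{ab}<\infty$ for distinct $a,b\in F$. The level sets of $\rho$ must be admissible, and $\rho(a)=a$ for $a\in F$. Here $\rho(x)$ denotes the value of $\rho$ on $[x]$.
\end{definition}

Models exist: take $F=\{a\}$ and $\rho\equiv a$. In a model, the minimal chain is restarted at $\rho$ when it leaves $J$, and no time is spent in $I\setminus F$. Formally, we take $E'=J$, $\Psi=\Phi$ and
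\begin{gather*}
H_{ja}(\lambda)=\EE_j[e^{-\lambda\zeta};\rho=a],\qquad\Lambda_{a\cdot}(\lambda)=\delta_a+\sum_{j\in J}q_{aj}\Phi_{j\cdot}(\lambda),\\
(M(\lambda)y)(a)=\lambda y(a)+\sum_{b\in F}w_{ab}\big(y(a)-y(b)\big)+\sum_{j\in E}q_{aj}\big(y(a)-H(\lambda)y(j)\big).
\end{gather*}
Thus $-M(\lambda)$ is the rate matrix of the fast-forwarded chain on $F$, with killing at rate $\lambda$ in the original time. The rows of $\Lambda$ are summable by (T). The series in $M$ converges absolutely, because
$$\sum_jq_{aj}(1-H_{ja}(\lambda))\le\mu_a(\rho\ne a)+\sum_{j\in J}q_{aj}\EE_j[1-e^{-\lambda\zeta}]<\infty .$$
The first identity in \eqref{ids} follows from the Markov property and the shift invariance of $\rho$. The second follows from the resolvent equation for $\Phi$, and the third from the first. Equality holds in \eqref{mass}. So Lemma \ref{glue} assigns an honest element of $\cR$ to each model, and we identify the model with it.

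\begin{lemma}\label{modelQ}
For a model the limits $q'_{ij}$, $i,j\in J\cup F$, of Lemma \ref{glue} exist. We have $q'_{ij}=q_{ij}$ if $j\in J$. For $b\in F$ and $i\neq b$,
\begin{equation}\label{excess}
q'_{ib}=q_{ib}+w_{ib}+\sum_{x\in X_b}q_{ix},\qquad X_b=\{x\in(I\setminus F)\cup J^\dagger:\rho(x)=b\},
\end{equation}
where $w_{ib}=0$ for $i\in J$, and the sum is finite. Finally, for $a\in F$,
$$-q'_{aa}\ge\sum_{b\in F}w_{ab}+\sum_{j\in J\cup F}q_{aj}.$$
\end{lemma}

\begin{proof}
For $a\in F$ and $k\in J$ the forward equation gives
$$(\lambda+q_k)\Lambda_{ak}=q_{ak}+\sum_{l\in J\setminus\{k\}}\Lambda_{al}q_{lk}.$$
The sum is finite and its terms decrease to zero as $\lambda\to\infty$. So $\lambda\Lambda_{ak}\to q_{ak}$.

As $\lambda\to\infty$, $H_{xb}(\lambda)$ decreases to $0$ for $x\in J$. For $x\notin J$ it equals $1_{\{\rho(x)=b\}}$. For $i\in J$ we have $(\lambda+q_i)H_{ib}=\sum_xq_{ix}H_{xb}$. For $i\in F\setminus\{b\}$ we have $-M_{ib}=w_{ib}+\sum_jq_{ij}H_{jb}$, where the series is dominated by one with sum $\mu_i(\rho=b)<\infty$. In both cases \eqref{excess} follows. The last claim follows by monotone convergence in $M_{aa}-\lambda$.
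\end{proof}

A model therefore has too large a rate into $F$, and its states in $F$ may be stable. We correct both defects by passing jumps through a new state that is left very quickly.

\begin{lemma}[Inserting a state]\label{insert}
Let $(F,\rho,w)$ be a model, $c\in I\setminus F$ and $b=\rho(c)$, and let $X\subset X_b$ be finite. There is an admissible set $B\subset\{\rho=b\}$ that contains $c$ and the points of $X$, but not $b$. Put $F'=F\cup\{c\}$, $\rho'=c$ on $B$, and $\rho'=\rho$ elsewhere. Change $w$ to $w'$ as follows:
\begin{itemize}
\item for $a\in F\setminus\{b\}$, split $w_{ab}$ in any fixed way as $w'_{ab}+w'_{ac}$;
\item fix any $w'_{bc}\geq0$;
\item put $w'_{cb}=s$, and $w'_{ca}=0$ for $a\neq b$.
\end{itemize}
Then $(F',\rho',w')\to(F,\rho,w)$ in $\cR$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Each point of $X\cup\{c\}$ lies in an admissible set not containing $b$. This follows from Proposition \ref{adm} and the admissibility of $[j^\dagger]$. Let $B$ be the union of these sets, intersected with $\{\rho=b\}$.

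Take $\lambda=1$ and $|g|\le1$, and let $y=M'^{-1}\Lambda'g$. Then $|y|\le1$. Only row $c$ of $M'$ depends on $s$, and this row gives $y(c)-y(b)=O(1/s)$, uniformly in $g$. Let $\bar y$ be $y$ with $y(c)$ replaced by $y(b)$, and let $y_F$ be the restriction of $y$ to $F$. By construction $H'\bar y=Hy_F$, and $M'\bar y=My_F$ on $F$. Hence $My_F=\Lambda g+O(1/s)$, and so $H'y=HM^{-1}\Lambda g+O(1/s)$. These estimates are uniform in $g$, so the rows of $R'(1)-R(1)$ have norm $O(1/s)$.
\end{proof}

\begin{lemma}[Moving a spare state]\label{move}
Assume {\rm(S)}. Let $(F,\rho,w)$ be a model and $b\in F$. Then the model is a limit of models $(F,\rho',w)$ in which $\rho'(c)=b$ for some $c\in I\setminus F$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. By (S) and the disjointness of the $Z_c$, there is $c\in K\setminus F$ with $\pi(Z_c)+\sum_{a\in F}\hat q_{ac}<\varepsilon$. By Proposition \ref{adm} there is an admissible $B$ that contains $c$ but no point of $F$ and satisfies $\pi(B)+\sum_{a\in F}\mu_a(B)<\varepsilon$. Put $\rho'=b$ on $B$ and $\rho'=\rho$ elsewhere. Then $\Lambda$ is unchanged, $H_{ja}$ changes by at most $\PP_j(B)\le\varepsilon/\pi_j$, and each entry of $M$ changes by at most $\varepsilon$. Now let $\varepsilon\to0$.
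\end{proof}

\section{Convergence of the resolvents}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity is Proposition \ref{nec}. Assume (T), (N) and (S), and let $\mathcal K$ be the closure in $\cR$ of the set of models. This is a non-empty Polish space of honest pseudo-resolvents.

For $i,j\in E$ and $n\ge1$, let $U_{ijn}$ be the set of $R\in\mathcal K$ for which there is $\lambda>n$ with $\lambda R_{ii}(\lambda)>1-1/n$ and
$$\big|\lambda(\lambda R_{ij}(\lambda)-\delta_{ij})-q_{ij}\big|<1/n .$$
If $q_{ij}=-\infty$, we require $\lambda(\lambda R_{ii}(\lambda)-1)<-n$ instead of the last inequality. These sets are open by Lemma \ref{TK}.

To prove that $U_{ijn}$ is dense, we approximate a given model by models in $U_{ijn}$. By Lemma \ref{insert} we may assume $i,j\in J\cup F$. If $j\in J$, the model already lies in $U_{ijn}$ by Lemmas \ref{glue} and \ref{modelQ}. So let $j=b\in F$. By Lemma \ref{move} we may assume that $\rho(c)=b$ for some $c\in I\setminus F$. We insert $c$ by Lemma \ref{insert}, with the following choices.
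\begin{itemize}
\item If $i=b$, take $w'_{bc}=n+1$. Then $q'_{bb}<-n$.
\item If $i\ne b$, take $X$ so large that $\sum_{x\in X_b\setminus X}q_{ix}<1/n$. If $i\in F$, also take $w'_{ib}=0$. By \eqref{excess}, $q_{ib}\le q'_{ib}<q_{ib}+1/n$.
\end{itemize}
In both cases the new model lies in $U_{ijn}$ for every $s$, and it converges to the old one as $s\to\infty$.

By Baire's theorem some $R$ lies in all the sets $U_{ijn}$. By Lemma \ref{TK} it is the resolvent of an honest transition function. The limits in \eqref{abel} therefore exist. For each $i,j$ the limit along some sequence $\lambda\to\infty$ is $q_{ij}$. Hence $P'(0)=Q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) It remains to show that (S) is necessary. Let $P$ realise $Q$, and suppose that \eqref{notS} holds. We claim that some $r(c)$ is isolated in $r(I)$. This is clear if $I$ is finite. Otherwise choose $c\in I\setminus F$ and an admissible set $B=B(c,\theta)$ containing no point of $F$. Then
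$$\sum_{c'\in I,\ c'\in B}\ \sum_{a\in F}\hat q_{ac'}\le\sum_{a\in F}\mu_a(B)<\infty .$$
By \eqref{notS}, $B$ contains only finitely many points of $I$, which proves the claim.

By \eqref{dist}, $v_c$ is bounded away from zero on $I\setminus\{c\}$. By \eqref{back}, $v_c(j)\ge1/(1+q_j)$ on $J$. At the adjoined state $v_c=1$. So \eqref{flux} gives $1-p_{cc}(t)=O(t)$, which contradicts $q_c=\infty$.

(b) Assume (T) and (N). By Proposition \ref{adm} there is a model with $F=I$ and $w=0$. As all rows are conservative, Lemma \ref{modelQ} gives $q'=q$. Lemmas \ref{glue} and \ref{TK} complete the proof.
\end{proof}

\section{Proof of Theorem \ref{nonborel}}

Let $E$ consist of states $o$, $c_n$, $x_{m,k}$ and $y_{n,m,k}$, where $n,m,k\ge1$. For $A\subset\mathbb N^2$ we define a rate matrix $Q^A$ by Table \ref{rates}. The instantaneous states are $o$ and the $c_n$. All other rows are conservative, and $y_{n,m,k}$ is absorbing if $(n,m)\notin A$. We call $\{x_{m,k}:k\geq1\}$ the $m$-th \emph{ladder}.

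\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
From & To & Rate of each jump\\ \hline
$o$ & every $c_n$ and every $x_{m,m}$ & $1$\\
$c_n$ & $o$ & $2^n$\\
$x_{m,k}$ & $x_{m,k+1}$ & $4^k$\\
$y_{n,m,k}$, $(n,m)\in A$ & $y_{n,m,k-1}$, $c_n$ and $x_{m,k}$ & $4^k$\\ \hline
\end{tabular}
\caption{\label{rates}The non-zero off-diagonal entries of $Q^A$. Here $y_{n,m,0}$ stands for $c_n$, and rates to the same state are added.}
\end{table}

Started at $x_{m,k}$, the minimal chain has mean lifetime $\frac43\,4^{-k}$, so (T) holds. The sets $[c_n]$ are admissible, so (N) holds. Condition (S) fails, since $\hat q_{oc_n}=1$.

The idea is that $c_n$ can be instantaneous only by sending infinitely many excursions down some column $y_{n,m,\cdot}$. This forces the top of the $m$-th ladder to be identified with $c_n$, and a ladder can serve only one state. Call $\sigma:\mathbb N\to\mathbb N$ a \emph{matching} for $A$ if it is injective and $(n,\sigma(n))\in A$ for all $n$.

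\begin{lemma}\label{tomatch}
If $Q^A$ is realisable, then $A$ has a matching.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{secnec}. By \eqref{back}, $\|r(x_{m,k+1})-r(x_{m,k})\|\le2\cdot4^{-k}$. So $r(x_{m,k})$ converges to some $\xi_m\in\cC$, and $\|\xi_m-r(x_{m,k})\|\le3\cdot4^{-k}$. By \eqref{flux} at $o$ and \eqref{dist},
\begin{equation}\label{cluster}
r(c_n)\to r(o),\qquad\xi_m\to r(o).
\end{equation}
The vectors $r(c_n)$ are distinct. So it suffices to show that for each $n$ there is $m$ with $(n,m)\in A$ and $\xi_m=r(c_n)$.

Suppose this fails for $c=c_n$. Let $G=\{m:\xi_m=r(c)\}$, which is finite by \eqref{cluster}. Let $L$ be the union of the ladders with index in $G$. By \eqref{cluster} and \eqref{dist} there is $\delta\in(0,1/3]$ such that $v_c\ge3\delta$ at $r(o)$, at $r(c_{n'})$ for $n'\ne n$, and at $\xi_m$ for $m\notin G$.

Recall that $q_jv_c(j)\ge\sum_xq_{jx}v_c(x)$ for stable $j$. Hence $v_c$ is non-increasing along each ladder, and $v_c\ge3\delta$ on the ladders outside $L$. If $(n',m)\in A$, then $n'\ne n$ or $m\notin G$, so
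$$v_c(y_{n',m,k})\ge\tfrac13\big(v_c(c_{n'})+v_c(x_{m,k})\big)\ge\delta .$$
At absorbing states $v_c=1$. Thus $v_c\geq\delta$ outside $L\cup\{c\}$, and \eqref{flux} gives
\begin{equation}\label{outside}
C:=\limsup_{t\downarrow0}\frac1t\sum_{k\notin L\cup\{c\}}p_{ck}(t)<\infty .
\end{equation}

Let $D\subset\hat E\setminus\{c\}$ be finite and put $f=R(\lambda)1_D$, so that $0\le f\le1/\lambda$. If $x_{m,k}\notin D$, then \eqref{gen} gives $(\lambda+4^k)f(x_{m,k})=4^kf(x_{m,k+1})$. So $f$ is eventually non-decreasing along each ladder. By the resolvent equation, $f(x)=r(x)\big(1_D+(1-\lambda)f\big)$. Hence $f(x_{m,k})\to f(c)$ as $k\to\infty$ when $m\in G$.

It follows that $f\le f(c)$ at all but finitely many points of $L$. At the exceptional points $x$ we have $p_{cx}(t)/t\to q_{cx}=0$. By \eqref{gen} and \eqref{outside},
$$\lambda f(c)=\lim_{t\downarrow0}\frac1t\sum_kp_{ck}(t)\big(f(k)-f(c)\big)\le\frac C\lambda .$$
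Letting $D$ increase to $\hat E\setminus\{c\}$ gives $\lambda(1-\lambda R_{cc}(\lambda))\le C$ for all $\lambda$. By \eqref{abel} this contradicts $q_c=\infty$.
\end{proof}

\begin{lemma}\label{frommatch}
If $A$ has a matching $\sigma$, then $Q^A$ is realised by an honest transition function.
\end{lemma}

\begin{proof}
We adjoin first the states $c_n$ and then the state $o$, using Lemma \ref{glue}.

\emph{Step 1: entrance laws.} Fix $n$ and write $y_k=y_{n,\sigma(n),k}$ and $x_k=x_{\sigma(n),k}$. Put $e_0=0$ and $e_k=3^k\Phi_{y_k\cdot}(\lambda)$. The backward equation gives
$$\big(1+\tfrac13\lambda4^{-k}\big)e_k=e_{k-1}+3^{k-1}\big(4^{-k}\delta_{y_k}+\Phi_{x_k\cdot}(\lambda)\big).$$
The last term has norm at most $(3/4)^k$. So $\|e_k\|\le3$, and $e_k$ converges in $\ell_1$ to a vector $\eta_n(\lambda)$. The limit is supported on the $x_k$ and $y_k$, and it satisfies the second identity in \eqref{ids} with $\Psi=\Phi$.

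Passing to the limit in the forward equation gives
$$(\lambda+q_j)\eta_n(\lambda)(j)=\sum_{l\ne j}\eta_n(\lambda)(l)\,q_{lj},\qquad j\in J,$$
with at most two non-zero terms. Applying this twice, we get $\eta_n(\lambda)(j)=O(\lambda^{-2})$ for each $j$. On the other hand, the recursion gives
$$\eta_n(\lambda)(y_l)=\frac{3^l}{\lambda+3\cdot4^l}\prod_{k>l}\big(1+\tfrac13\lambda4^{-k}\big)^{-1}.$$
At $\lambda=4^l$ this yields $\lambda\|\eta_n(\lambda)\|\ge3^l/5$.

\emph{Step 2: the states $c_n$.} Let $\Gamma_n\in\cT$ be the event that $Y$ is absorbed at $c_n$ or eventually climbs the ladder $\sigma(n)$. These events are disjoint. Put
$$H_{ic_n}=\EE_i[e^{-\lambda\zeta};\Gamma_n],\qquad\Lambda_n=\delta_{c_n}+\eta_n,\qquad M_n=2^n+\lambda\Lambda_n\one .$$
For $i$ in the support of $\Lambda_n$ we have $H_{ic_n}=1-\lambda\Phi\one(i)$, and $H_{ic_{n'}}=0$ for $n'\ne n$. In view of \eqref{onepoint}, Lemma \ref{glue} applies with $F=\{c_1,\dots,c_N\}$, the rows $\Lambda_n$, and the diagonal matrix with entries $M_n$. As $N\to\infty$ the resulting pseudo-resolvents increase, and hence converge in $\cR$, to
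$$\Psi=\Phi+\sum_nH_{\cdot c_n}\Lambda_n/M_n .$$
The $\Lambda_n$ have disjoint supports, so each column of this sum has at most one non-zero term. We may therefore read off the limits from Lemma \ref{glue}.

For $i\in J$ we have $\lambda H_{ic_n}\to q_{ic_n}$, as in Lemma \ref{modelQ}. By Step 1, $\lambda\eta_n(\lambda)(j)\to0=q_{c_nj}$ for $j\in J$, and the non-decreasing function $M_n-\lambda$ tends to infinity. Hence $\Psi$ is the resolvent of a transition function on $E'=E\setminus\{o\}$ whose derivative is the restriction of $Q^A$.

\emph{Step 3: the state $o$.} We have $\Psi\one(c_n)=\Lambda_n\one/M_n\le4\cdot2^{-n}$. Also $\Psi\one(x_{m,m})\le\frac43\,4^{-m}+\Psi\one(c_n)$ if $m=\sigma(n)$, and the last term is absent if $m$ is not a value of $\sigma$. Thus $\sum_jq_{oj}\Psi\one(j)<\infty$. Apply Lemma \ref{glue} to $\Psi$ and $F=\{o\}$, with
$$H=\one-\lambda\Psi\one,\qquad\Lambda=\delta_o+\sum_jq_{oj}\Psi_{j\cdot},\qquad M=\lambda\Lambda\one .$$
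The identities \eqref{ids} follow from the resolvent equation and \eqref{onepoint}. Equality holds in \eqref{mass}.

It remains to compute the limits. For each $j$, at most two states $i$ with $q_{oi}>0$ have $\Psi_{ij}\neq0$, so $\lambda\Lambda_{oj}\to q_{oj}$. By Fatou's lemma $M-\lambda\to\infty$. Next, $\lambda H_{c_no}=2^n\lambda/M_n\to2^n$. Finally, a stable state $i$ has a conservative row with finitely many non-zero entries, all in $E'$. So \eqref{abel} gives $\lambda H_{io}\to0=q_{io}$. By Lemma \ref{TK} we obtain an honest transition function with derivative $Q^A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonborel}]
By Lemma \ref{TK}, the resolvents of transition functions, and those of honest transition functions, form Borel subsets of $\cR$. By \eqref{abel}, the map from a resolvent to its matrix $Q$ is Borel. So both sets in the theorem are analytic.

The trees on $\mathbb N$ that have an infinite branch form a complete analytic set \cite[Theorem 27.1]{Kechris}. Enumerate the finite sequences of natural numbers as $s_1=\emptyset,s_2,\dots$. For a tree $T$, let $A_T$ consist of the pairs $(n,n)$ with $n\ne1$, and of the pairs $(n,m)$ such that $s_m\in T$ extends $s_n$ by one term.

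If $T$ has an infinite branch, send each node of the branch to the next one and fix all other nodes. This is a matching for $A_T$. Conversely, let $\sigma$ be a matching. Then $\sigma(1)\neq1$, and injectivity gives $\sigma^{k+1}(1)\ne\sigma^k(1)$ for all $k$. So the sequences $s_{\sigma^k(1)}$ form an infinite branch of $T$.

The maps $T\mapsto A_T$ and $A\mapsto Q^A$ are continuous, and the matrices $Q^A$ form a compact family. By Lemmas \ref{tomatch} and \ref{frommatch}, $Q^{A_T}$ belongs to either of the two sets exactly when $T$ has an infinite branch.
\end{proof}

\section{Proof of Proposition \ref{adm}}\label{secadm}

Suppose that the admissible sets separate the points of $I$. Given $a\neq b$, let $B$ be admissible with $a\in B$ and $b\notin B$. Then $\hat q_{ab}\le\mu_a(\Omega\setminus B)<\infty$. Finiteness of all $\hat q_{ab}$ implies that the $Z_c$ are disjoint up to null sets. The remaining expression in (N) is then at most $\mu_a(\Omega\setminus B)+\mu_b(B)<\infty$.

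Conversely, assume (N). After changing the $\varphi_a$ on a null set, the $Z_c$ are disjoint. Enumerate $I$ as $a_1,a_2,\dots$. Call a set in $\cT$ \emph{saturated} if each $Z_c$ is either contained in it or disjoint from it. All sets constructed in the next three steps are saturated.

\emph{An exhaustion.} Choose $t_m>0$ with $\pi(\{\varphi_{a_m}>t_m\}\setminus Z)\le2^{-m}$. By the Borel--Cantelli lemma, $\psi=\sup_m\varphi_{a_m}/t_m$ is finite almost everywhere outside $Z$. So the sets
$$W_k=\bigcup_{m\le k}Z_{a_m}\cup\big(\{\psi\le k\}\setminus Z\big)$$
increase to $\Omega$ up to a null set. They satisfy $\mu_c(W_k\setminus Z_c)<\infty$ for all $c\in I$ and all $k$.

\emph{Disjoint sets carrying the exit measures.} For $a\ne b$, let $V_{ab}$ be the union of $Z_a$, of $\{\varphi_a>\varphi_b\}\setminus Z$, and of those $Z_c$, $c\ne a,b$, with $\hat q_{ac}>\hat q_{bc}$. By (N), both $\mu_a(\Omega\setminus V_{ab})$ and $\mu_b(V_{ab})$ are finite. Fix $a$. For each $a_m\neq a$ choose $k_m$ with $\mu_a(\Omega\setminus(V_{aa_m}\cup W_{k_m}))\le2^{-m}$, and put
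$$C_a=\bigcap_{m:\,a_m\ne a}(V_{aa_m}\cup W_{k_m}).$$
Then $\mu_a(\Omega\setminus C_a)\le1$, and $\mu_b(C_a\setminus Z_b)<\infty$ for $b\ne a$. Therefore the sets
$$D_{a_n}=C_{a_n}\setminus\Big(W_n\cup\bigcup_{m<n}C_{a_m}\Big)$$
are pairwise disjoint and satisfy
\begin{equation}\label{home}
\mu_a\big(\Omega\setminus(D_a\cup Z_a)\big)<\infty,\qquad a\in I.
\end{equation}

\emph{Separation.} Call $c$ a child of $a$ if $Z_c\subset D_a$. Each state is the child of at most one state, and it comes later than that state in the enumeration. Let $T_a$ consist of $a$ and its descendants, and put
$$B_a=Z_a\cup\bigcup_{c\in T_a}D_c .$$
If $c\in T_a$, then $B_a\supset D_c\cup Z_c$. If $c\notin T_a$, then $c\notin B_a$ and $B_a\cap(D_c\cup Z_c)\subset Z_a$. By \eqref{home} and $\hat q_{ca}<\infty$, the set $B_a$ is admissible. It contains $a$ but no earlier state. So the admissible sets separate the points of $I$.

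Finally, fix $c\in I$. For each $a_m\ne c$ choose an admissible set $A_m$ that contains $c$ but not $a_m$, and put $A_m=\Omega$ if $a_m=c$. The sets $W_k\setminus Z$ are admissible and contain no point of $I$. Hence the sets $\big(\bigcap_{m\le k}A_m\big)\setminus(W_k\setminus Z)$ are admissible, contain $c$, and decrease to $Z_c$ up to a null set. \qed

\end{document}
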